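\documentclass[reqno]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\en}{\operatorname{en}}
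\def\a{\alpha}
\def\e{\varepsilon}
\def\f{\varphi}
\def\w{\omega}
\def\sm{C^{\infty}}
\def\ra{\rightarrow}

\title{\textsc{\textbf{Invariant Distributions and global theory of quasiperiodic cocycles in compact Lie groups, for every irrational frequency}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be any compact connected Lie group and $\a$ any irrational number. We prove that a generic smooth cocycle in $\T\times G$ over the rotation by $\a$, homotopic to the identity, is Distributionally Uniquely Ergodic (DUE). There is no smallness condition and no arithmetic condition. In this generality, the statement becomes false if the homotopy assumption is dropped, or if two frequencies are allowed.

The proof has two independent parts. Over every minimal translation of $\T^d$, DUE is generic in the closure of reducible cocycles. For $d=1$ this closure is the whole homotopy class, which removes the arithmetic condition from the global density theorems of Krikorian and Karaliolios.

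We also prove Katok's conjecture on cohomologically rigid diffeomorphisms for all cocycles in $\T^d\times G$, and for all cocycles in $\T\times G/H$.

\textbf{Key words}: Invariant Distributions, Quasiperiodic cocycles, Reducibility, Compact Lie groups, Liouville frequencies

\textbf{Mathematics Subject Classification}: 37C55
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The setting}

Let $f$ be a smooth diffeomorphism of a closed manifold $M$. Every $f$-invariant distribution is an obstruction to solving
\begin{equation}\label{eq cohom}
\psi\circ f-\psi=\f
\end{equation}
in $\sm(M)$. One calls $f$ \textit{Distributionally Uniquely Ergodic} (DUE) if its invariant distributions are the multiples of one probability measure. By the Hahn-Banach theorem, this means that eq.~\eqref{eq cohom} is solvable for a dense set of functions $\f$ of mean zero. If it is solvable for all of them, $f$ is called \textit{cohomologically rigid}. A conjecture of A.~Katok predicts that a cohomologically rigid diffeomorphism is smoothly conjugate to a Diophantine translation of a torus.

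Throughout, $G$ is a compact connected Lie group and $P=G/H$, with $H$ a closed subgroup. A vector $\a\in\T^d=\R^d/\Z^d$ and a mapping $A\in\sm(\T^d,G)$ define the \textit{cocycle}
\[
(\a,A):\T^d\times P\ra\T^d\times P,\qquad (x,p)\mapsto(x+\a,A(x)p).
\]
We write $SW^\infty_\a(\T^d,G)\equiv\sm(\T^d,G)$ for the space of cocycles over $\a$, and $SW^{\infty,1}_\a(\T^d,G)$ for the component where $A$ is homotopic to the constant $\Id$. A cocycle is \textit{reducible} if $A=B(\cdot+\a)\,a\,B^{-1}$ for some $a\in G$ and $B\in\sm(\T^d,G)$. A property is \textit{generic} if it holds on a dense $G_\delta$ set.

Avila, Fayad and Kocsard \cite{AFK} found DUE cocycles in every $\T\times P$. They let the frequency vary, and their method yields Liouville frequencies. Karaliolios \cite{K14} fixed a Diophantine $\a\in\T^d$ and proved that DUE is generic in a neighborhood of constants in $SW^\infty_\a(\T^d,SU(2))$, refining a theorem of Eliasson \cite{El} on unique ergodicity. For $d=1$ and $\a$ \textit{recurrent Diophantine} (infinitely many images of $\a$ under the Gauss map satisfy the same Diophantine condition), he deduced that DUE is generic in all of $SW_\a^\infty(\T,SU(2))$, and that this space contains no counterexample to Katok's conjecture. In \cite{K17} he excluded counterexamples for general $P$ in the same two regimes. Genericity of DUE for general $P$ in these regimes is also stated there, with a reference to \cite{AFK,K14} for the proof.

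The recurrent Diophantine condition comes from the global density theorem for reducible cocycles, proved under that condition by Krikorian \cite{Kr01} for $SU(2)$ and by Karaliolios \cite{K16} for semisimple groups. For arbitrary irrational frequencies, the closest result is that of Hou, Pan and Zhou \cite{HPZ}: \textit{analytic} $SO(3)$-cocycles of degree $0$ are almost reducible. See \cite{IM} for analytic matrix cocycles with vanishing accelerations. The treatment of non-zero degree in \cite{HPZ} still requires a recurrent Diophantine frequency.

\subsection{Statement of the results}

Our main theorem has no hypothesis on the group, on the arithmetics of the irrational frequency, or on the size of the cocycle.

\begin{thm}\label{thm main}
For every irrational $\a\in\T$ and every compact connected Lie group $G$, a generic cocycle in $SW^{\infty,1}_\a(\T,G)$ is DUE on $\T\times G/H$ for all closed subgroups $H$.
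\end{thm}

If $G$ is simply connected, for instance $G=SU(2)$, this is the space of all cocycles over $\a$. The theorem is the conjunction of the next two.

\begin{thm}\label{thm closure}
Let $d\geq1$, let $\a\in\T^d$ be minimal, and let $\RR_\a$ be the closure of reducible cocycles in $SW^\infty_\a(\T^d,G)$. A generic cocycle in $\RR_\a$ is DUE on $\T^d\times G/H$ for all closed subgroups $H$.
\end{thm}

\begin{thm}\label{thm density}
For every irrational $\a\in\T$, reducible cocycles are $\sm$-dense in $SW^{\infty,1}_\a(\T,G)$.
\end{thm}

On the way we prove that, for every irrational $\a$, smooth cocycles of degree $0$ in $SW^{\infty,1}_\a(\T,G)$ are almost reducible (theorem \ref{thm ar}) and form an open and dense set (theorem \ref{thm degree}).

With several frequencies, we obtain the local theorem of \cite{K14} for all semisimple groups.

\begin{cor}
If $\a\in\T^d$ is Diophantine and $G$ is semisimple, then DUE is generic in a neighborhood of constants in $SW^\infty_\a(\T^d,G)$.
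\end{cor}

\begin{proof}
The local density theorem (\cite{Kr99}, in the form given in \cite{K16}) states that, under these hypotheses, $\RR_\a$ contains a neighborhood of constants.
\end{proof}

Theorem \ref{thm main} retains two hypotheses: trivial homotopy and $d=1$. Neither can be removed.

\begin{prop}\label{prop sharp}
Let $\a\in\T^d$ be Diophantine.
\begin{enumerate}
\item If $d=1$, the non-trivial component of $SW^\infty_\a(\T,SO(3))$ contains an open and dense set of cocycles which are not ergodic on $\T\times SO(3)$.
\item If $d\geq2$, the space $SW^{\infty,1}_\a(\T^d,G_2)$ contains a non-empty open set of cocycles which are not ergodic on $\T^d\times G_2$. Here $G_2$ is the compact exceptional group, which is simply connected.
\end{enumerate}
\end{prop}

The first item confirms the expectation, expressed in \cite{K14}, that DUE is rare in that component; see also \cite{K26} for its cocycles of degree $0$.

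Finally, we turn to Katok's conjecture. Let $\g$ be the Lie algebra of $G$.

\begin{thm}\label{thm katok}
Let $(\a,A)$ be any smooth cocycle in $\T^d\times P$, $P=G/H$. Suppose that at least one of the following holds:
\begin{enumerate}
\item[(a)] $P=G$;
\item[(b)] $\Ad(H)$ fixes a non-zero vector of $[\g,\g]$;
\item[(c)] $d=1$.
\end{enumerate}
If $(\a,A)$ is cohomologically rigid, then $P$ is a torus and $(\a,A)$ is smoothly conjugate to a Diophantine translation.
\end{thm}

Hence, if $P$ is not a torus, the coboundaries of the cocycles of theorem \ref{thm main} form a dense proper subspace of the functions of mean zero. This subspace is meagre, by the open mapping theorem.

\section{Facts from algebra and arithmetics}

\subsection{Compact Lie groups}

We realize $G$ as a group of unitary matrices, and $|\cdot|$ is the operator norm. We have $\g=\mathfrak z\oplus\g'$, where $\mathfrak z$ is the center and $\g'=[\g,\g]$. The subgroup $G'$ with Lie algebra $\g'$ has finite fundamental group. We fix an invariant scalar product on $\g$.

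Representations $(\pi,V)$ are unitary and finite dimensional. For a closed subgroup $K$, we denote by $\Pi_K=\int_K\pi(k)\,dk$ the orthogonal projection on the space $V^K$ of $K$-fixed vectors.

The next lemma plays the role that roots of Legendre polynomials play in \cite{K14}. Induction through zeros of spherical functions was used by Bannai, Nakata, Okuda and Zhao \cite{BNOZ} to construct unitary designs.

\begin{lem}\label{lem tori}
For every representation of $G$ there exist maximal tori $\TT_1,\dots,\TT_n$ such that $\Pi_{\TT_1}\cdots\Pi_{\TT_n}=\Pi_G$.
\end{lem}

\begin{proof}
We use induction on $\dim G$. If $G$ is a torus, there is nothing to prove. Otherwise, the quotient of $G$ by its center has an element of order $2$; let $z\in G$ be a lift. The identity component $K$ of the centralizer of $z$ is a proper subgroup containing a maximal torus through $z$. Thus $z\in K$, and the maximal tori of $K$ are maximal in $G$.

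On the orthogonal complement $\mathfrak p$ of the Lie algebra of $K$ we have $\Ad(z)=-1$. The curves $e^{tX}K$, $X\in\mathfrak p$, are the geodesics of $G/K$ through the base point, so each $g\in G$ can be written $e^Xk$ with $X\in\mathfrak p$, $k\in K$. Therefore $g^{-1}=k^{-1}ze^Xz^{-1}\in KgK$, and the operators $M(g)=\Pi_K\pi(g)\Pi_K$ are self-adjoint. So are the products $M(g)M(g')=\int_KM(gkg')\,dk$, and hence the $M(g)$ commute.

Let $v_1,\dots,v_l$ be an orthonormal basis of $V^K\ominus V^G$ made of common eigenvectors. If $l=0$, then $\Pi_G=\Pi_K$ and we are done by induction. The eigenvalue $\langle\pi(g)v_i,v_i\rangle$ is a real continuous function of $g$ with mean zero, so it vanishes at some $g_i$. Consequently $M(g_1)\cdots M(g_l)=\Pi_G$. Put $c_i=g_1\cdots g_i$ and multiply on the right by $\pi(c_l)^{-1}$:
\[
\Pi_K\,\Pi_{c_1Kc_1^{-1}}\cdots\Pi_{c_lKc_l^{-1}}=\Pi_G .
\]
The induction hypothesis applies to each factor.
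\end{proof}

The group $G$ acts on functions on $P$ by $\pi(g)\f=\f(g^{-1}\cdot)$.

\begin{lem}\label{lem abelian}
If $G'$ acts non-trivially on $P$, there is a finite dimensional invariant space $\EE\subset\sm(P)$ of functions of mean zero in which every abelian subgroup of $G$ fixes a non-zero vector.
\end{lem}

\begin{proof}
By the Peter-Weyl theorem, $G'$ acts non-trivially on some $G$-irreducible $V\subset\sm(P)$. As $G'$ is normal, $V^{G'}=0$. Let $\EE$ be spanned by the functions $\f\bar\psi-\int\f\bar\psi$, with $\f,\psi\in V$. An abelian subgroup has a common eigenvector $\f\in V$, and fixes $|\f|^2-\int|\f|^2\in\EE$. We must show that $|\f|$ is not constant.

Suppose that it is. For $p\in P$ and $X\in\g'$ with $e^X=\Id$, the function $t\mapsto\f(e^{tX}p)$ is a trigonometric polynomial of constant modulus, so it equals $ce^{2i\pi kt}$. The loop $e^{tX}$ has finite order in $\pi_1(G')$, whence $k=0$. Such vectors $X$ span $\g'$, so $\f\in V^{G'}$, a contradiction.
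\end{proof}

\subsection{Functional spaces}

We write $\|\cdot\|$ for the supremum norm, $\|\cdot\|_s$ for the $C^s$ norm, and $H^s$ for Sobolev spaces. Given an integer $r\geq1$, a length $\ell>0$ and $F:\R\ra G$, set
\[
\nu(F)=\max_{1\leq i\leq r}\|\partial^iF\|^{1/i},\qquad
N_\ell(F)=\sum_{i=0}^r\frac{\ell^i}{i!}\|\partial^iF\| .
\]
Both quantities are unchanged by translations and by $F\mapsto F^{-1}=F^*$. The Leibniz formula gives
\begin{equation}\label{eq leibniz}
\nu(F_1F_2)\leq\nu(F_1)+\nu(F_2),\qquad N_\ell(F_1F_2)\leq N_\ell(F_1)N_\ell(F_2).
\end{equation}
We also use the Hadamard-Kolmogorov inequalities for vector valued functions on $\R$: $\|\partial^iY\|\leq C_j\|Y\|^{1-i/j}\|\partial^jY\|^{i/j}$ for $0\leq i\leq j$.

\subsection{Arithmetics}

We identify $\a$ with its lift in $[0,1)^d$. It is \textit{Diophantine} if $\operatorname{dist}(k\cdot\a,\Z)\geq c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. The convergents $p_k/q_k$ of an irrational number $\a$ satisfy
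\[
\frac1{2q_{k+1}}<|\e_k|<\frac1{q_{k+1}},\qquad \e_k=q_k\a-p_k .
\]
In particular, each point of $\T$ is within $2/q_k$ of some $j\a$ with $0\leq j<q_k$.

Let $u_n\in C^0(\T,\R)$ satisfy $u_{n+m}\leq u_n+u_m(\cdot+n\a)$. Cutting $n$ into blocks of length $m$, and using unique ergodicity of the rotation by $m\a$, we get
\begin{equation}\label{eq subadd}
\limsup_{n\ra\infty}\frac1n\max u_n\leq\frac1m\int_\T u_m\qquad\text{for every }m\geq1 .
\end{equation}

\section{Cocycles in $\T^d\times G$}

\subsection{The dynamics}

The iterates of $(\a,A)$ are $(n\a,A_n)$, where $A_n=A(\cdot+(n-1)\a)\cdots A(\cdot)$. With a representation $(\pi,V)$ we associate the operator
\[
(Uu)(x)=\pi(A(x))^{-1}u(x+\a).
\]
It acts on $V$-valued functions and distributions, and is unitary on $L^2(\T^d,V)$. Let $\sE$ be its spectral measure on the unit circle. If $d=1$ and $\mathbf e$ is multiplication by $e^{2i\pi x}$, then
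\begin{equation}\label{eq cov}
\mathbf e^{-1}U\mathbf e=e^{2i\pi\a}U,\qquad \mathbf e^{-1}\sE(I)\mathbf e=\sE(e^{-2i\pi\a}I).
\end{equation}

\subsection{Flat cocycles and connections}

\begin{defn}
A cocycle is \emph{flat} if
\[
A(x)=\Phi(x+\a)\,a\,\Phi(x)^{-1},\qquad \Phi(x+k)=\Phi(x)h(k)\quad(k\in\Z^d),
\]
where $\Phi\in\sm(\R^d,G)$, $h:\Z^d\ra G$ is a morphism, and $a\in G$ commutes with $h(\Z^d)$. The abelian group $\Gamma$ generated by $a$ and $h(\Z^d)$ is its \emph{monodromy group}. For $d=1$ we write $h$ for $h(1)$.
\end{defn}

If $\f$ is a $\Gamma$-invariant function on $P$, then
\begin{equation}\label{eq inv fn}
(x,p)\mapsto\f(\Phi(x)^{-1}p)
\end{equation}
is well defined on $\T^d\times P$ and is invariant under the flat cocycle.

\begin{lem}\label{lem flat red}
Let $d=1$. A flat cocycle for which $h$ and $a$ lie in a common torus is reducible. This is the case for every flat cocycle homotopic to $\Id$.
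\end{lem}

\begin{proof}
Write $h=e^X$ with $X$ tangent to the torus. Then $B(x)=\Phi(x)e^{-xX}$ is $1$-periodic, and $A=B(\cdot+\a)\,e^{\a X}a\,B^{-1}$.

For the second claim, lift $\Phi$ and $a$ to the universal cover $\mathfrak z\times\tilde G'$, and define $\tilde h$ by $\tilde\Phi(\cdot+1)=\tilde\Phi\tilde h$. The lift $\tilde\Phi(\cdot+\a)\tilde a\tilde\Phi^{-1}$ of a contractible loop is $1$-periodic, so $\tilde h$ and $\tilde a$ commute. In a compact simply connected group, two commuting elements lie in a common maximal torus \cite{Bo}.
\end{proof}

For $d=1$, a \textit{connection} is a periodic mapping $\w:\R\ra\g$. Its parallel frame $\Phi_\w:\R\ra G$ solves $\partial\Phi_\w=\w\Phi_\w$, $\Phi_\w(0)=\Id$. A cocycle $(\beta,R)$ acts on connections by
\[
(\beta,R)^*\w=R^{-1}\w(\cdot+\beta)R-R^{-1}\partial R .
\]
The parallel frame of $(\beta,R)^*\w$ is $R^{-1}\Phi_\w(\cdot+\beta)$, up to a constant factor on the right. Differentiation gives
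\begin{equation}\label{eq defect}
\partial\big(\Phi_\w(\cdot+\beta)^{-1}R\,\Phi_\w\big)
=-\Phi_\w(\cdot+\beta)^{-1}R\,\big((\beta,R)^*\w-\w\big)\,\Phi_\w .
\end{equation}
Thus a cocycle preserving a connection is flat.

\subsection{Cocycles of degree $0$}

Let $d=1$ and $\a$ be irrational. With $U$ taken in the adjoint representation,
\begin{equation}\label{eq an}
a_n:=A_n^{-1}\partial A_n=\sum_{j=0}^{n-1}U^ja_1 .
\end{equation}
The sequence $\|a_n\|=\|\partial A_n\|$ is subadditive, and we set
\[
\en(A)=\lim_{n\ra\infty}\frac1n\|\partial A_n\|=\inf_{n\geq1}\frac1n\|\partial A_n\| .
\]
This is an upper semicontinuous function of $A\in C^1$. Up to the choice of norm, it is the energy of \cite{K16}, the length of the degree of \cite{Kr01,Fr}. We say that $A$ has \textit{degree $0$} if $\en(A)=0$.

\section{Invariant Distributions and DUE}

In this section $d\geq1$ and $\a$ is minimal.

\subsection{Reduction to one representation}

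\begin{lem}\label{lem criterion}
Suppose that, for every non-trivial irreducible representation $(\pi,V)$, the equation
\begin{equation}\label{eq inv}
u(\cdot+\a)=\pi(A)\,u,\qquad u\in\mathcal D'(\T^d,V),
\end{equation}
has only the solution $0$. Then $(\a,A)$ is DUE on every $\T^d\times G/H$.
\end{lem}

\begin{proof}
Let $T$ be an invariant distribution on $\T^d\times G$. For $v\in V$, the formula $\langle u,\f\rangle=\langle T,\f(x)\pi(g)v\rangle$ defines a solution of eq.~\eqref{eq inv}. It vanishes if $\pi$ is irreducible and non-trivial. If $\pi$ is trivial, it is constant, by minimality of $\a$. Products of functions of $x$ with matrix coefficients span a dense subspace of $\sm(\T^d\times G)$, so $T$ is a multiple of the Haar measure. Finally, composition with the average over right translations by $H$ embeds the invariant distributions on $\T^d\times G/H$ into those on $\T^d\times G$.
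\end{proof}

\subsection{Proof of theorem \ref{thm closure}}

As in \cite{K14}, resonant conjugations are used to send Fourier modes to infinity. We follow their effect by compactness, so that no estimates are needed.

Let $\CC=\{B(\cdot+\a)B^{-1}:B\in\sm(\T^d,G)\}$. If $\TT$ is a maximal torus and $X$ is tangent to it with $e^X=\Id$, the choice $B(x)=e^{x_1X}$ shows that the constant $e^{\a_1X}$ is in $\CC$. These constants are dense in $\TT$, because $\a_1$ is irrational. Conjugation $A\mapsto B(\cdot+\a)AB^{-1}$ is a homeomorphism preserving $\CC$. Hence $\CC$ is dense in $\RR_\a$.

Fix a non-trivial irreducible $(\pi,V)$ and $s\in\N$. For a compact set $\mathcal K\subset H^{-s}(\T^d,V)$, let $\GG(\mathcal K)$ be the set of $A$ for which eq.~\eqref{eq inv} has no solution in $\mathcal K$. It is open, since the equation passes to the limit when $A$ converges in $\sm$ and $u$ in $H^{-s}$.

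We regard $V$ as the space of constant functions. Call a subspace $W\subset V$ \textit{admissible} if, for all compact $\mathcal K$,
\[
\mathcal K\cap W=\emptyset\ \Longrightarrow\ \Id\in\overline{\GG(\mathcal K)\cap\CC}.
\]
The space $V$ is admissible, since the solutions of eq.~\eqref{eq inv} for $A=\Id$ are the constants. Conjugation by $B$ maps $\GG(\pi(B)^{-1}\mathcal K)$ onto $\GG(\mathcal K)$. So, for admissible $W$ and any $B\in\sm(\T^d,G)$,
\begin{equation}\label{eq adm}
\mathcal K\cap\pi(B)W=\emptyset\ \Longrightarrow\ B(\cdot+\a)B^{-1}\in\overline{\GG(\mathcal K)\cap\CC}.
\end{equation}

\begin{lem}\label{lem adm}
If $W$ is admissible and $\TT$ is a maximal torus, then $\Pi_\TT W$ is admissible.
\end{lem}

\begin{proof}
Choose $X$ tangent to $\TT$, with $e^X=\Id$, on which no non-zero weight of $\pi$ vanishes. Let $B_n(x)=e^{nx_1X}$, $n\geq1$. For $w\in V$, the function $\pi(B_n)w$ has mean $\Pi_\TT w$, and its Fourier spectrum lies in $n\Z^d$.

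Let $\mathcal K$ be compact and disjoint from $\Pi_\TT W$. Suppose that $\mathcal K$ meets $\pi(B_n)W$ for infinitely many $n$. A sequence of intersection points then converges to some $u\in\mathcal K$, with $\hat u(0)\in\Pi_\TT W$ and $\hat u(k)=0$ for $k\neq0$. This is impossible.

By eq.~\eqref{eq adm}, the constant $e^{n\a_1X}$ thus belongs to $\overline{\GG(\mathcal K)\cap\CC}$ for all large $n$. A subsequence of these constants tends to $\Id$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm closure}]
Here $\Pi_G=0$, so $\{0\}$ is admissible by lemmas \ref{lem tori} and \ref{lem adm}. If $0\notin\mathcal K$, eq.~\eqref{eq adm} shows that $\GG(\mathcal K)\cap\CC$ is dense in $\CC$. Thus $\GG(\mathcal K)\cap\RR_\a$ is open and dense in the Baire space $\RR_\a$. The sets
\[
\mathcal K_{s,n}=\{u:\ \|u\|_{H^{1-s}}\leq n,\ \|u\|_{H^{-s}}\geq1/n\}
\]
are compact in $H^{-s}$, and their union over $s,n\geq1$ is $\mathcal D'(\T^d,V)\setminus\{0\}$. We intersect the sets $\GG(\mathcal K_{s,n})$ over the countably many $\pi,s,n$, and apply lemma \ref{lem criterion}.
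\end{proof}

\section{Almost reducibility in degree $0$}

\subsection{The main ideas}

In this section and the next, $d=1$ and $\a$ is irrational.

\begin{thm}\label{thm ar}
\begin{enumerate}
\item There is $\delta>0$, depending only on $G$, such that $\en(A)<\delta$ implies $\en(A)=0$.
\item Let $\en(A)=0$ and $s,L\in\N$. There is a constant $C$ such that, for arbitrarily large values of $Q$, some flat cocycle $A'=\Phi'(\cdot+\a)a'\Phi'^{-1}$ satisfies
\[
\|A-A'\|_s\leq Q^{-L},\qquad\|\partial^i\Phi'\|\leq CQ^i\quad(0\leq i\leq s).
\]
\end{enumerate}
\end{thm}

If $A$ is homotopic to $\Id$, then by lemma \ref{lem flat red} this is almost reducibility, with an error smaller than any negative power of the size of the conjugation.

The proof starts from an iterate of the cocycle which is close to the identity. We embed it approximately in a flow, namely the parallel transport of a connection. This connection is almost unique, and therefore almost invariant under the cocycle. That improves the bounds on the derivatives of the iterates, and the argument can be repeated. Approximate embedding in a flow is a classical tool of averaging theory \cite{Ne}. The use of the times $q_k$ is modelled on renormalization \cite{Kr01} and on the theory of circle diffeomorphisms, where the analogue of theorem \ref{thm density} is due to Yoccoz \cite{Yo}.

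We fix an integer $r\geq5$. In this section, constants $C$ depend only on $G$ and $r$.

\subsection{The basic lemmas}

\begin{lem}\label{lem embed}
There exist $\rho,\eta_0>0$, depending only on $G$ and $r$, with the following property. Let $\e\neq0$, $0<\eta\leq\eta_0$ and $B\in\sm(\T,G)$ satisfy $\|B-\Id\|\leq\rho$ and $|\e|\nu(B)\leq\eta$. Then there is $\w\in\sm(\T,\g)$ with
\[
\|\partial^i\w\|\leq C|\e|^{-i-1}\qquad(0\leq i\leq r),
\]
such that every cocycle $(\beta,R)$ which commutes with $(\e,B)$ and has $|\e|\nu(R)\leq\eta$ satisfies
\[
\big\|\partial^i\big((\beta,R)^*\w-\w\big)\big\|\leq C|\e|^{-i-1}\eta^{r-1}\qquad(0\leq i\leq r-1).
\]
\end{lem}

\begin{proof}
We substitute $\e x$ for $x$, which turns $\w$ into $Y(x)=\e\w(\e x)$. We may thus take $\e=1$, provided that we allow functions of an arbitrary fixed period and obtain constants independent of that period. Let $\mathcal X$ be the Banach space of continuous $\g$-valued functions of that period.

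\textit{An auxiliary equation.} For small $Y\in\mathcal X$, let $\Lambda(Y)=\log T_Y\in\mathcal X$, where
\[
T_Y(x)=\Phi_Y(x+1)\Phi_Y(x)^{-1}=\Id+\sum_{n\geq1}\int_{0<t_1<\dots<t_n<1}Y(x+t_n)\cdots Y(x+t_1)\,dt .
\]
The series shows that $\Lambda$ is smooth on a ball around $0$. The radius, and the bounds on each derivative, are independent of the period. Moreover $\Lambda(0)=0$ and $D\Lambda(0)=\mathcal I$, where $\mathcal IZ=\int_0^1Z(\cdot+t)\,dt$.

Choose a real $\kappa\in C_c^\infty(\R)$ of integral $1$ whose moments of orders $1,\dots,r$ vanish. After a dilation, $\|\partial\kappa\|_{L^1}\leq1/4$. The operator $S$ of convolution by $\kappa$ satisfies
\begin{equation}\label{eq S}
\|S(1-\mathcal I)Z\|\leq\|\partial SZ\|\leq\tfrac14\|Z\|,\qquad\|(1-S)Z\|\leq C\|\partial^jZ\|\quad(j\leq r).
\end{equation}
Define
\[
\Theta(Y)=(1-S)Y+S\Lambda(Y).
\]
Since $D\Theta(0)=1-S(1-\mathcal I)$, we have $\|D\Theta-1\|\leq1/2$ on a ball $\|Y\|<\rho_1$, with $\rho_1<1$ independent of the period. On this ball,
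\begin{equation}\label{eq bilip}
\|Y'-Y\|\leq2\|\Theta(Y')-\Theta(Y)\| .
\end{equation}
Further, $\Theta$ has a smooth inverse on the ball of radius $\rho_1/2$, with uniformly bounded derivatives of each order. The mappings $\Lambda$, $\Theta$ and $\Theta^{-1}$ commute with translations.

\textit{Construction of the connection.} Take $\eta_0=\rho_1/4$, and $\rho$ so small that $\|S\log B\|\leq\rho_1/4$. Let $Y=\Theta^{-1}(S\log B)$. Then $\|Y\|\leq\rho_1/2$, and $Y=S(\log B+Y-\Lambda(Y))$ is smooth. We differentiate in $t$ the identity
\[
Y(\cdot+t)=\Theta^{-1}\big(S\log B(\cdot+t)\big),
\]
and its image under $\Lambda$. Since $\|\partial^iB\|\leq\eta^i$, the chain rule gives
\begin{equation}\label{eq slow}
\|\partial^i\log B\|+\|\partial^iY\|+\|\partial^i\Lambda(Y)\|\leq C\eta^i\qquad(1\leq i\leq r).
\end{equation}
This proves the first estimate of the lemma. The error $E=\Lambda(Y)-\log B$ satisfies $SE=-(1-S)Y$, that is, $E=(1-S)(E-Y)$. By eqs.~\eqref{eq S} and \eqref{eq slow}, $\|E\|\leq C\eta^r$. Hence $\|T_Y-B\|\leq C\eta^r$.

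\textit{Almost invariance.} Let $Y'=(\beta,R)^*Y$. Then $\|Y'\|\leq\|Y\|+\eta<\rho_1$ and $\|\partial^{r-1}Y'\|\leq C\eta^{r-1}$. Also
\[
T_{Y'}=R(\cdot+1)^{-1}T_Y(\cdot+\beta)R,\qquad B=R(\cdot+1)^{-1}B(\cdot+\beta)R,
\]
the second identity being the commutation relation. Thus $\|T_{Y'}-B\|\leq C\eta^r$, and so $\|\Lambda(Y')-\Lambda(Y)\|\leq C\eta^r$. By eq.~\eqref{eq S}, $\|(1-S)(Y'-Y)\|\leq C\eta^{r-1}$. Now eq.~\eqref{eq bilip} yields $\|Y'-Y\|\leq C\eta^{r-1}$. The derivative of order $r-1$ of $Y'-Y$ obeys the same bound, and interpolation gives it for the intermediate ones.
\end{proof}

We measure the growth of the derivatives of the iterates by
\[
M(n)=\max\big(1,\nu(A_1),\dots,\nu(A_n)\big).
\]

\begin{lem}\label{lem start}
$\limsup_{n\ra\infty}M(n)/n\leq3r\en(A)$.
\end{lem}

\begin{proof}
Let $\gamma>\en(A)$, and fix $m$ with $\|\partial A_m\|\leq\gamma m$. For $\ell=1/(\gamma n)$ and $n\ra\infty$,
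\[
N_\ell(A_m)\leq1+m/n+O(n^{-2}),\qquad N_\ell(A)=1+O(n^{-1}).
\]
By eq.~\eqref{eq leibniz}, $N_\ell(A_j)\leq3$ for all $j\leq n$ when $n$ is large. Hence $\|\partial^iA_j\|\leq3\,i!\,(\gamma n)^i\leq(3r\gamma n)^i$ for $1\leq i\leq r$.
\end{proof}

\begin{lem}\label{lem step}
There is $\delta_r\in(0,1)$, depending only on $G$ and $r$, with the following property. Suppose that $M(q_k)\leq\delta_rq_k$, and put $Q=q_{k+1}$ and $\eta_k=M(q_k)/Q$. Then there exist $h\in G$ and $\Phi\in\sm(\R,G)$ with $\Phi(\cdot+1)=\Phi h$, such that the mappings $\tilde A_j=\Phi(\cdot+j\a)^{-1}A_j\Phi$ satisfy
\begin{equation}\label{eq step}
\|\partial^i\Phi\|\leq CQ^i,\qquad\|\partial^i\tilde A_j\|\leq CQ^i\eta_k^{r-1}\qquad(1\leq i\leq r,\ 0\leq j\leq q_k).
\end{equation}
Moreover,
\begin{equation}\label{eq long}
M(n)\leq CQ\qquad\text{for }n\leq Q\eta_k^{2-r}.
\end{equation}
\end{lem}

\begin{proof}
Write $q=q_k$, $M=M(q)$ and $b=A_q(0)$. By the pigeonhole principle, $|b^m-\Id|\leq\rho/2$ for some $1\leq m\leq C$.

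The cocycle relation gives $A_q(j\a)=A_j(\e_k)\,b\,A_j(0)^{-1}$. For $0\leq j<q$, this is within $M/q$ of a conjugate of $b$. Every $x$ is within $2/q$ of such a $j\a$, so $A_q(x)$ is within $3M/q$ of a conjugate of $b$. Each factor of
\[
A_{mq}(x)=A_q(x+(m-1)\e_k)\cdots A_q(x)
\]
is then within $(m+3)M/q$ of that same conjugate. If $\delta_r$ is small, it follows that
\[
\|A_{mq}-\Id\|\leq\rho/2+m(m+3)\delta_r\leq\rho .
\]

We apply lemma \ref{lem embed} with $\e=m\e_k$, $B=A_{mq}$ and $\eta=m^2\eta_k$. This is allowed for small $\delta_r$, since $\nu(B)\leq mM$, $1/(2Q)\leq|\e|\leq m/Q$ and $\eta_k\leq\delta_r$. Its conclusion holds for $(\beta,R)=(j\a,A_j)$, $0\leq j\leq q$. Let $\Phi=\Phi_\w$ and $h=\Phi(1)$. Differentiating $\partial\Phi=\w\Phi$ and eq.~\eqref{eq defect} gives eq.~\eqref{eq step}.

In particular, $N_{1/Q}(\tilde A_j)\leq1+C\eta_k^{r-1}$ for $j\leq q$. Let $n\leq Q\eta_k^{2-r}$. As $\eta_k\leq q/Q$, we have $n/q\leq\eta_k^{1-r}$. So $\tilde A_n$ is a product of at most $1+\eta_k^{1-r}$ translates of such $\tilde A_j$, and $N_{1/Q}(\tilde A_n)\leq C$ by eq.~\eqref{eq leibniz}. Since $N_{1/Q}(\Phi)\leq C$, we obtain $N_{1/Q}(A_n)\leq C$, which gives eq.~\eqref{eq long}.
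\end{proof}

\subsection{Iteration}

Let $C_1\geq1$ be the constant in eq.~\eqref{eq long}. We decrease $\delta_r$ so that $C_1^2\delta_r\leq1/2$.

\begin{lem}\label{lem iter}
If $\en(A)<\delta_r/(3r)$, then lemma \ref{lem step} applies for all large $k$, and $\eta_k\leq q_{k+1}^{-1/2}$ for infinitely many $k$.
\end{lem}

\begin{proof}
The first claim follows from lemma \ref{lem start}. For large $k$, let $k'$ be the largest index with $q_{k'}\leq q_{k+1}\eta_k^{2-r}$. Then $k'>k$, and eq.~\eqref{eq long} gives
\[
M(q_{k'})\leq C_1q_{k+1}=C_1\frac{M(q_k)}{\eta_k},\qquad
\eta_{k'}\leq C_1\frac{q_{k+1}}{q_{k'+1}}\leq C_1\eta_k^{r-2}.
\]
Since $r\geq5$ and $\eta_k\leq\delta_r$,
\[
M(q_{k'})\eta_{k'}\leq C_1^2\eta_k^{r-4}\,M(q_k)\eta_k\leq\tfrac12M(q_k)\eta_k .
\]
So $M(q_k)\eta_k=q_{k+1}\eta_k^2$ tends to $0$ along the sequence $k,k',k'',\dots$
\end{proof}

\subsection{Proof of theorem \ref{thm ar}}

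For the first item, take $r=5$ and $\delta=\delta_5/15$. For the indices given by lemma \ref{lem iter} and $n=\lfloor q_{k+1}\eta_k^{-3}\rfloor$, eq.~\eqref{eq long} gives $\en(A)\leq M(n)/n\leq C\eta_k^3$, which tends to $0$.

For the second item, let $r\geq\max(5,s)$, to be chosen at the end. Take $k$ as in lemma \ref{lem iter}, and $Q,\Phi,h$ as in lemma \ref{lem step}. Then
\[
\|\partial^i\tilde A_1\|\leq CQ^{i-(r-1)/2}\qquad(1\leq i\leq r).
\]
Put $a=\tilde A_1(0)$. Since $\tilde A_1(1)=h^{-1}ah$, we have $|ah-ha|\leq CQ^{-(r-3)/2}$.

By the {\L}ojasiewicz inequality on the compact analytic manifold $G\times G$, there is $\theta\in(0,1]$, depending only on $G$, such that every pair $(h,a)$ is within $C|ah-ha|^\theta$ of a commuting pair. So there is a commuting pair $(h',a')$ within $C\sigma$ of $(h,a)$, where
\[
\sigma=Q^{-\theta(r-3)/2}.
\]
Write $h'=he^Z$, with $|Z|\leq C\sigma$. Fix a smooth function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Set $\Phi'=\Phi e^{\chi Z}$ on $[0,1]$, and extend it by $\Phi'(\cdot+1)=\Phi'h'$. The extension is smooth, because near $1$ both definitions give $\Phi e^Z$. It satisfies $\|\partial^i\Phi'\|\leq CQ^i$ for $i\leq r$.

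On $[0,2]$ we have $\Phi'=\Phi\Psi$, with $\Psi$ within $C\sigma$ of $\Id$ in the $C^r$ norm. The cocycle $A'=\Phi'(\cdot+\a)a'\Phi'^{-1}$ is flat, and on $[0,1]$
\[
A-A'=\Phi(\cdot+\a)\big(\tilde A_1-\Psi(\cdot+\a)a'\Psi^{-1}\big)\Phi^{-1}.
\]
For $0\leq i\leq r$, the $i$-th derivative of the middle factor is bounded on $[0,1]$ by $CQ^i\sigma$. Hence $\|A-A'\|_s\leq CQ^s\sigma$. It suffices to choose $r$ with $\theta(r-3)/2>s+L$, and then $k$ large. \qed

\section{Genericity of degree $0$}

\begin{thm}\label{thm degree}
Consider a component of $SW^\infty_\a(\T,G)$ whose homotopy class has finite order in $\pi_1(G)$. In this component, cocycles of degree $0$ form an open and dense set, and flat cocycles are dense.
\end{thm}

By lemma \ref{lem flat red}, this implies theorem \ref{thm density}, and so completes the proof of theorem \ref{thm main}.

\subsection{Review of complex cocycles}

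For a continuous $\bA:\T\ra GL(n,\C)$, let $L_1\geq\dots\geq L_n$ be the Lyapunov exponents of $(\a,\bA)$, and $L^j=L_1+\dots+L_j$. Each $L^j$ is upper semicontinuous in the $C^0$ topology. The cocycle is \textit{$k$-dominated} if it has a continuous invariant splitting $E^+\oplus E^-$, with $\dim E^+=k$, such that some iterate expands each unit vector of $E^+(x)$ more than each unit vector of $E^-(x)$. Let $\Pi_\bA(x)$ be the projection on $E^+(x)$ along $E^-(x)$.

We use the following classical facts (cf. \cite{Ru}). Domination is $C^0$-open. On $k$-dominated cocycles, $\Pi_\bA\in C^0$ and $L^k(\bA)$ depend smoothly on $\bA\in C^0$, by the implicit function theorem applied to the graph transform. Moreover,
\begin{equation}\label{eq ruelle}
\frac{d}{dt}\Big|_{t=0}L^k(\bA e^{tX})=\operatorname{Re}\int_\T\tr(\Pi_\bA X)\,dx .
\end{equation}
Indeed, the perturbed bundle $E^+$ is a graph of size $O(t)$ over the unperturbed one. In the coordinate given by the latter, the perturbed cocycle acts by $\bA(1+t\Pi_\bA X)+O(t^2)$.

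If $\bA$ is holomorphic in a strip, then $t\mapsto L^j(\bA(\cdot+it))$ is convex. We need two results of Avila, Jitomirskaya and Sadel \cite[theorems 1.4 and 1.2]{AJS}, valid for every irrational $\a$.
\begin{enumerate}
\item[(Q)] The right derivatives of this function lie in the discrete set $\frac{2\pi}{n!}\Z$.
\item[(D)] If $L_k(\bA)>L_{k+1}(\bA)$, then $\bA$ is $k$-dominated if and only if $t\mapsto L^k(\bA(\cdot+it))$ is affine near $0$.
\end{enumerate}

For an analytic $A:\T\ra G$, we apply this to $\Ad A$ acting on $\g'_\C$. We write $L^j(A,t)$ for $L^j(\Ad A(\cdot+it))$, and $\kappa^j(A)$ for its right derivative at $t=0$. We have $L^j(A,0)=0$. The exponents sum to zero, because $\det\Ad A=1$, so $\kappa^j(A)\geq0$.

The next lemma is a weak form of the equality between acceleration and degree proved in \cite{HPZ}.

\begin{lem}\label{lem acc}
If $A$ is analytic, its homotopy class has finite order, and all $\kappa^j(A)$ vanish, then $\en(A)=0$.
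\end{lem}

\begin{proof}
By eq.~\eqref{eq an}, the $\mathfrak z$-component of $a_n$ is a Birkhoff sum of that of $a_1$. The mean of the latter is the integral of a closed form along the loop $A$, so it is zero. This component of $a_n$ is therefore $o(n)$, uniformly.

Suppose that $\g'\neq0$. For small $y>0$ and $0\leq t\leq y$, the three lines theorem gives
\[
\log|\Ad A_n(x+it)|\leq\frac ty\max_{x'\in\T}\log|\Ad A_n(x'+iy)| .
\]
The left side is $t|\ad a_n(x)|+O(t^2)$, since $i\ad a_n(x)$ is Hermitian with symmetric spectrum. We divide by $t$, let $t\ra0$ and use eq.~\eqref{eq subadd}. This gives $\limsup\|\ad a_n\|/n\leq L^1(A,y)/y$, which tends to $0$ with $y$. As $\ad$ is injective on $\g'$, the lemma follows.
\end{proof}

\subsection{Instability of non-zero degree}

\begin{prop}\label{prop unstable}
Every non-empty open set $\mathcal O\subset\sm(\T,G)$ contains an analytic $A$ for which all $\kappa^j(A)$ vanish.
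\end{prop}

We will show that a persistent non-zero slope would force a gap in the spectrum of $U$, which eq.~\eqref{eq cov} forbids. The idea of Step 2, that a vanishing derivative makes an invariant object extend across the real axis, comes from Avila's global theory \cite{Av}.

\begin{proof}
Analytic mappings are dense. By (Q), we can choose an analytic $A\in\mathcal O$ minimizing $\sum_j\kappa^j$. Suppose that the minimum is positive.

By convexity and (Q), there is $y>0$ such that $A$ is holomorphic near $|\operatorname{Im}z|\leq2y$, and $L^j(A,t)=t\kappa^j(A)$ for all $j$ and $0\leq t\leq2y$. For $t>0$ the exponents have sum zero and are not all zero. So there is $k$ with $L_k>L_{k+1}$ for $0<t<2y$, and $\kappa^k(A)>0$. By (D), $\Ad A(\cdot+it)$ is $k$-dominated for these $t$.

Let $\BB$ be the real Banach space of continuous $1$-periodic mappings $\{|\operatorname{Im}z|\leq y\}\ra\g'_\C$ which are holomorphic inside and $\g'$-valued on $\R$. By symmetry and the maximum principle, the supremum norm $\|\cdot\|_\BB$ equals the supremum norm on the line $\operatorname{Im}z=y$. For small $F\in\BB$, the cocycle $A_F=Ae^F$ is analytic and lies in $\mathcal O$.

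\textit{Step 1: $L^k(A_F,y)$ is constant for small $F$.} By convexity and upper semicontinuity,
\[
\kappa^j(A_F)\leq L^j(A_F,y)/y\leq\kappa^j(A)+o(1)\qquad(F\ra0).
\]
By (Q), $\kappa^j(A_F)\leq\kappa^j(A)$ for small $F$ and all $j$. Minimality forces equality.

For small $F$, the cocycles $\Ad A_F(\cdot+it)$ with $y/2\leq t\leq y$ are $k$-dominated. By (D), $L^k(A_F,\cdot)$ is affine on this interval. Its slope is continuous in $F$, so by (Q) it equals $\kappa^k(A)$. The convex function $L^k(A_F,\cdot)$ thus has the same slope at $0^+$ and on $[y/2,y]$. Hence $L^k(A_F,y)=y\kappa^k(A)$.

\textit{Step 2: an invariant section.} Let $\Pi_F(z)$, for $\operatorname{Im}z=y$, be the projection associated with $\Ad A_F(\cdot+iy)$. Extend the invariant scalar product $\C$-bilinearly, and define $\Xi_F(z)\in\g'_\C$ by
\[
\langle\Xi_F(z),X\rangle=i\tr(\Pi_F(z)\ad X)\qquad(X\in\g'_\C).
\]
Invariance of the splitting gives
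\begin{equation}\label{eq xi}
\Xi_F(z+\a)=\Ad(A_F(z))\,\Xi_F(z).
\end{equation}
We have $\Xi_0\neq0$. Otherwise eq.~\eqref{eq ruelle}, in the direction $i\ad(A^{-1}\partial A)$, would show that the derivative of $L^k(A,\cdot)$ at $y$ is zero, whereas it is $\kappa^k(A)>0$.

For $Y\in\BB$ and small $F$ and $t$, the cocycle $A_Fe^{tY}$ is of the form $A_{F'}$ with $F'\in\BB$ small. By Step 1 and eq.~\eqref{eq ruelle},
\[
\operatorname{Im}\int_\T\langle\Xi_F,Y\rangle(x+iy)\,dx=0 .
\]
Let $\sum c_ne^{2i\pi nz}$ be the Fourier series of $\Xi_F$ on the line $\operatorname{Im}z=y$. Taking $Y=Xe^{-2i\pi nz}+\bar Xe^{2i\pi nz}$, we find $\operatorname{Im}\langle c_n-\overline{c_{-n}},X\rangle=0$ for all $X\in\g'_\C$. So $c_{-n}=\overline{c_n}$, and the Fej\'er means of the series belong to $\BB$. They converge uniformly on the line, hence in $\BB$.

Therefore $\Xi_F\in\BB$, and eq.~\eqref{eq xi} holds in the whole strip. The mapping $F\mapsto\Xi_F$ is differentiable with values in $\BB$, since $\BB$ is a closed subspace of the continuous functions on the line.

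\textit{Step 3: a spectral gap.} Write $\Xi=\Xi_0$, and let $UY=\Ad(A^{-1})Y(\cdot+\a)$. Let $\dot\Xi:\BB\ra\BB$ be the derivative of $F\mapsto\Xi_F$ at $0$, which is a bounded operator. Equation \eqref{eq xi} reads $U\Xi_F=\Ad(e^F)\Xi_F$. Hence $U\Xi=\Xi$, and
\begin{equation}\label{eq dot}
(U-1)\,\dot\Xi(F)=[F,\Xi]\qquad\text{for all }F\in\BB .
\end{equation}
For real $x$, the operator $\ad\Xi(x)$ is antisymmetric. Its spectrum does not depend on $x$, by eq.~\eqref{eq xi} and minimality. Let $\pm i\lambda_j$ be its non-zero eigenvalues; there are some, because $\Xi\neq0$. Then
\[
\mathsf N=1-\prod_j\big(1+\lambda_j^{-2}(\ad\Xi)^2\big)
\]
is, on the real axis, the orthogonal projection on the range of $\ad\Xi$. It is a non-zero bounded projection of $\BB$ commuting with $U$. It can be written $(\ad\Xi)\mathsf N'$, with $\mathsf N'$ a real polynomial in $\ad\Xi$.

Let $\f\in\mathsf N\BB$. Then $\f=[F,\Xi]$ for $F=-\mathsf N'\f$. By eq.~\eqref{eq dot}, $\psi=\mathsf N\dot\Xi(F)$ satisfies
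\[
(U-1)\psi=\f,\qquad\psi\in\mathsf N\BB,\qquad\|\psi\|_\BB\leq C_0\|\f\|_\BB,
\]
with $C_0$ independent of $\f$. By iteration, $\f=(U-1)^n\psi_n$ with $\|\psi_n\|_\BB\leq C_0^n\|\f\|_\BB$.

Now let $U$ act on $L^2(\T,\g'_\C)$, and let $I$ be the arc $|\lambda-1|<1/(2C_0)$. We get $\|\sE(I)\f\|_{L^2}=O(2^{-n})$, so $\sE(I)\f=0$. The complex span of $\BB$ is dense in $L^2$, whence $\sE(I)\mathsf N=0$. As $\mathsf N$ commutes with $\mathbf e$, eq.~\eqref{eq cov} gives $\sE(e^{2i\pi n\a}I)\mathsf N=0$ for all $n\in\Z$. These arcs cover the circle, so $\mathsf N=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm degree}]
Cocycles of degree $0$ are dense by proposition \ref{prop unstable} and lemma \ref{lem acc}. They form an open set by upper semicontinuity of $\en$ and the first item of theorem \ref{thm ar}. By the second item, each of them is a limit of flat cocycles.
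\end{proof}

\section{Proof of theorem \ref{thm katok}}

Suppose that $(\a,A)$ is cohomologically rigid on $\T^d\times P$. It is then uniquely ergodic, so $\a$ is minimal and continuous invariant functions are constant. Let $V\subset\sm(P)$ be a finite dimensional invariant space of functions of mean zero. Composition with the cocycle acts on $\sm(\T^d,V)$ as $U$, and commutes with the fiberwise orthogonal projection on $V$. With the open mapping theorem, we obtain that
\begin{equation}\label{eq iso}
U-1\text{ is an isomorphism of the Fr\'echet space }\sm(\T^d,V).
\end{equation}

\subsection{Abelian fibers}

Suppose that $G'$ acts trivially on $P$. After dividing by the kernel of the action, $P=G=\T^w$. Then $A(x)=Mx+\f(x)$, with $M$ an integer matrix and $\f:\T^d\ra\R^w$. Averaging over the fibers shows that the translation by $\a$ is cohomologically rigid, so a conjugation makes $\f$ constant.

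If $M\neq0$, some character of $\T^w$ gives $Uu=e^{2i\pi(m\cdot x+c)}u(\cdot+\a)$ with $m\neq0$. The functions $U^n1$ are then orthonormal. Their partial sums are unbounded in $L^2$, so $1$ is not in the range of $U-1$, against \eqref{eq iso}. Thus the cocycle is conjugate to a translation, and a cohomologically rigid translation is Diophantine, by Fourier series.

It remains to reach a contradiction when $G'$ acts non-trivially. Under this assumption, case (a) is contained in case (b).

\subsection{Case (b): an invariant connection}

The group $H$ fixes a non-zero vector $X_0$ in some simple ideal $\g_1$ of $\g'$. The mapping $X\mapsto\langle X,\Ad(\cdot)X_0\rangle$ embeds the representation $\g_1$ in $\sm(P)$. So $U-1$ is bijective on $\sm(\T^d,\g_1)$.

Let $\bar A=\Ad A|_{\g_1}$. It takes values in the adjoint group $G_1$ of $\g_1$, whose Lie algebra we identify with $\g_1$. We solve
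\[
(U-1)\w_i=\bar A^{-1}\partial_i\bar A\qquad(1\leq i\leq d).
\]
These equations say that the connection $\sum\w_i\,dx_i$ is invariant under $(\a,\bar A)$. Its curvature $\partial_i\w_j-\partial_j\w_i-[\w_i,\w_j]$ is then fixed by $U$, and so it vanishes.

Hence there is $\Phi:\R^d\ra G_1$ with $\partial_i\Phi=\w_i\Phi$ and $\Phi(0)=\Id$. Periodicity of the $\w_i$ gives $\Phi(\cdot+k)=\Phi h(k)$ for a morphism $h$. By eq.~\eqref{eq defect} in each variable, $\Phi(\cdot+\a)^{-1}\bar A\Phi$ is constant, and this constant commutes with $h$ because $\bar A$ is periodic. So $\bar A$ is flat.

The orbit $P_1=G_1X_0$ is a non-trivial equivariant quotient of $P$. Lemma \ref{lem abelian} and eq.~\eqref{eq inv fn} provide a non-constant smooth invariant function on $\T^d\times P_1$, and thus on $\T^d\times P$. This is a contradiction.

\subsection{Case (c): one frequency}

The adjoint representation need not occur in $\sm(P)$, so we argue differently. We first show that the degree vanishes. The trace that we use is a weighted version of the index of a pair of projections \cite{ASS}.

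By eq.~\eqref{eq an} and von Neumann's ergodic theorem, $a_n/n$ converges in $L^2$ to a bounded measurable $D:\T\ra\g$ with $\Ad(A^{-1})D(\cdot+\a)=D$.

\begin{lem}\label{lem flux}
Let $(\pi,V)$ be a representation for which \eqref{eq iso} holds. Then $d\pi(D)=0$ almost everywhere.
\end{lem}

\begin{proof}
Let $\bA=\pi(A)$, and let $\bD$ be multiplication by $d\pi(D)$. It commutes with $U$ and with $\mathbf e$. Let $\Pi_+$ be the projection on Fourier modes $k\geq0$, and
\[
J=U\Pi_+U^{-1}-\Pi_+=\bA^{-1}[\Pi_+,\bA].
\]
This operator has the smooth kernel
\[
\bA(x)^{-1}\,\frac{\bA(x')-\bA(x)}{1-e^{2i\pi(x-x')}},
\]
whose value on the diagonal is $d\pi(a_1(x))/2i\pi$. So $J$ is of trace class, and $\mu(I)=\tr(\sE(I)\bD J)$ is a complex measure on the unit circle. Its total mass is
\begin{equation}\label{eq mass}
\tr(\bD J)=\frac1{2i\pi}\int_\T\tr\big(d\pi(D)\,d\pi(a_1)\big)=\frac1{2i\pi}\int_\T\tr\big(d\pi(D)^2\big).
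\end{equation}
For the last equality, invariance of $D$ allows us to replace $a_1$ by $a_n/n$, and we let $n\ra\infty$.

The operator $F=\mathbf e^{-1}\Pi_+\mathbf e-\Pi_+$ has finite rank, and $\mathbf e^{-1}J\mathbf e=J+UFU^{-1}-F$. The product of $UFU^{-1}-F$ with any bounded operator commuting with $U$ has trace zero. Conjugating by $\mathbf e$ and using eq.~\eqref{eq cov}, we find $\mu(I)=\mu(e^{-2i\pi\a}I)$. So $\mu$ is a multiple of the Lebesgue measure.

On the other hand, by \eqref{eq iso}, $J=(U-1)^2J'$, where $J'$ maps $L^2$ continuously into $\sm$. In particular $J'$ is of trace class. For arcs $I$ centered at $1$, this gives $|\mu(I)|=O(|I|^2)$. Hence $\mu=0$. As $d\pi(D)$ is anti-Hermitian, eq.~\eqref{eq mass} concludes the proof.
\end{proof}

We may assume that $G$ acts faithfully on $P$. The lemma and the Peter-Weyl theorem then give $D=0$. By eq.~\eqref{eq subadd} with $u_n=|a_n|$, we have $\en(A)=0$.

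Let $(\pi,\EE)$ be given by lemma \ref{lem abelian}. By \eqref{eq iso}, there are $s$ and $C$ such that
\begin{equation}\label{eq apriori}
\|u\|\leq C\|(U-1)u\|_s\qquad\text{for all }u\in\sm(\T,\EE).
\end{equation}
Take $Q,A',\Phi'$ from theorem \ref{thm ar}, with $L=s+1$. Let $\f\in\EE$ be a unit vector fixed by the monodromy group of $A'$. The function $u=\pi(\Phi')\f$ is $1$-periodic, with $\|u\|=1$ and $\|u\|_s=O(Q^s)$. It is invariant under $(\a,A')$, so
\[
(U-1)u=\big(\pi(A)^{-1}-\pi(A')^{-1}\big)\,u(\cdot+\a).
\]
The $C^s$ norm of the right side is $O(Q^{-1})$. For large $Q$ this contradicts eq.~\eqref{eq apriori}, and theorem \ref{thm katok} is proved. \qed

\section{Necessity of the hypotheses of theorem \ref{thm main}}

The counterexamples are flat cocycles to which lemma \ref{lem flat red} does not extend.

\begin{lem}\label{lem rigid}
Let $\a\in\T^d$ be Diophantine. Let $A$ be flat, with monodromy group $\Gamma\simeq(\Z/2)^j$ fixing no non-zero vector of $\g$. Then all cocycles in a $\sm$ neighborhood of $A$ are smoothly conjugate to $A$.
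\end{lem}

\begin{proof}
Write $Y\in\sm(\T^d,\g)$ as $\Ad(\Phi)Z$, where $Z(\cdot+k)=\Ad(h(k))^{-1}Z$. In terms of $Z$, the operator $U-1$ is $\Ad(a)^{-1}Z(\cdot+\a)-Z$. We split $\g$ according to the characters $\chi:\Gamma\ra\{\pm1\}$; the trivial one does not occur. The $\chi$-component of $Z$ has Fourier modes $\xi\in\frac12\Z^d$ such that $e^{2i\pi\xi\cdot k}=\chi(h(k))$ for all $k$. On such a mode, $U-1$ is multiplication by $\chi(a)e^{2i\pi\xi\cdot\a}-1$.

If $\xi=0$, then $\chi\circ h$ is trivial, so $\chi(a)=-1$ and the multiplier is $-2$. If $\xi\neq0$, its modulus is at least $\frac12|e^{4i\pi\xi\cdot\a}-1|\geq c|\xi|^{-\tau}$. Thus $U-1$ is invertible on $\sm(\T^d,\g)$, with a fixed loss of derivatives.

The mapping $\Psi(B)=B(\cdot+\a)AB^{-1}$ is a smooth tame mapping of $\sm(\T^d,G)$ to itself, and
\[
\Psi(B)^{-1}\frac d{dt}\Big|_{t=0}\Psi(Be^{tY})=\Ad(B)(U-1)Y .
\]
Its derivative is therefore invertible at every $B$, and the inverses form a smooth tame family. By the Nash-Moser theorem \cite[theorem III.1.1.1]{Ha}, such a mapping is locally invertible. Its image thus contains a neighborhood of $A=\Psi(\Id)$.
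\end{proof}

\begin{proof}[Proof of proposition \ref{prop sharp}]
By eq.~\eqref{eq inv fn}, a flat cocycle with finite monodromy group is not ergodic on $\T^d\times G$, and neither are its conjugates.

For the first item, flat cocycles are dense in the non-trivial component by theorem \ref{thm degree}. They are not reducible, so $h$ and $a$ do not lie in a common torus. Two commuting rotations with this property are half-turns about orthogonal axes. They generate a group $(\Z/2)^2$ with no non-zero fixed vector in $so(3)$, and lemma \ref{lem rigid} applies.

For the second item we use the classical subgroup $(\Z/2)^3$ of $G_2$ (cf. \cite{Bo}). The imaginary octonions have a basis $e_u$, indexed by $u\in(\Z/2)^3\setminus\{0\}$, with $e_ue_v=\pm e_{u+v}$ for $u\neq v$. The characters $\zeta$ of $(\Z/2)^3$ act by automorphisms $e_u\mapsto\zeta(u)e_u$, and form a subgroup $\Gamma\subset G_2$. On $e_u\wedge e_v$ they act by $\zeta(u+v)$, where $u+v\neq0$. So $\Gamma$ fixes no non-zero vector of $so(7)\supset\g_2$.

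Let $h_1,h_2,a$ generate $\Gamma$, and put $h(k)=h_1^{k_1}h_2^{k_2}$. A bundle over $\T^2$ with connected and simply connected fiber has a section. Hence there is a smooth $\Phi$, depending only on $(x_1,x_2)$, with $\Phi(\cdot+k)=\Phi h(k)$. The flat cocycle $\Phi(\cdot+\a)a\Phi^{-1}$ factors through $\T^2$, so it is homotopic to $\Id$, because $\pi_1(G_2)=\pi_2(G_2)=0$. Lemma \ref{lem rigid} applies again.
\end{proof}

\section{Conclusions and remarks}

For one-frequency cocycles homotopic to the identity, neither the density of reducibility nor the genericity of DUE depends on the group or on the arithmetics of the frequency. The failures found in proposition \ref{prop sharp} have an algebraic source: commuting elements of $G$ which do not lie in a common torus.

Two questions are not settled here. The first is whether DUE is generic in $SW^{\infty,1}_\a(\T^d,SU(2))$ for $d\geq2$. That algebraic obstruction is absent in $SU(2)$, and by theorem \ref{thm closure} density of reducible cocycles would suffice. Our proof of density, however, uses $d=1$ in both of its parts. The second is Katok's conjecture for $d\geq2$ and fibers not covered by theorem \ref{thm katok}, such as $SO(n+1)/SO(n)$ with $n\geq3$.

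\begin{thebibliography}{BNOZ}

\bibitem[Av]{Av} A. Avila, Global theory of one-frequency Schr\"odinger operators, \textit{Acta Math.} 215 (2015), 1--54.

\bibitem[AFK]{AFK} A. Avila, B. Fayad and A. Kocsard, On manifolds supporting distributionally uniquely ergodic diffeomorphisms, \textit{J. Differential Geom.} 99 (2015), 191--213.

\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya and C. Sadel, Complex one-frequency cocycles, \textit{J. Eur. Math. Soc.} 16 (2014), 1915--1935.

\bibitem[AvSS]{ASS} J. Avron, R. Seiler and B. Simon, The index of a pair of projections, \textit{J. Funct. Anal.} 120 (1994), 220--237.

\bibitem[BNOZ]{BNOZ} E. Bannai, Y. Nakata, T. Okuda and D. Zhao, Explicit construction of exact unitary designs, arXiv:2009.11170.

\bibitem[Bo]{Bo} A. Borel, Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes, \textit{T\^ohoku Math. J.} 13 (1961), 216--240.

\bibitem[El]{El} L. H. Eliasson, Ergodic skew-systems on $\T^d\times SO(3,\R)$, \textit{Ergodic Theory Dynam. Systems} 22 (2002), 1429--1449.

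\bibitem[Fr]{Fr} K. Fr\c{a}czek, On the degree of cocycles with values in the group $SU(2)$, \textit{Israel J. Math.} 139 (2004), 293--317.

\bibitem[Ha]{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \textit{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem[HPZ]{HPZ} X. Hou, Y. Pan and Q. Zhou, Dynamical classification of analytic one-frequency quasi-periodic $SO(3,\R)$-cocycles, arXiv:2311.17537.

\bibitem[IM]{IM} \textit{Invariant metrics and almost reducibility of analytic matrix cocycles}, preprint, arXiv:2612.42696.

\bibitem[Ka14]{K14} N. Karaliolios, Invariant Distributions and local theory of quasiperiodic cocycles in $\T^d\times SU(2)$, arXiv:1407.4763.

\bibitem[Ka16]{K16} N. Karaliolios, Global aspects of the reducibility of quasiperiodic cocycles in semisimple compact Lie groups, \textit{M\'em. Soc. Math. Fr.} 146 (2016).

\bibitem[Ka17]{K17} N. Karaliolios, Cohomological rigidity and the Anosov-Katok construction, arXiv:1711.02732.

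\bibitem[Ka26]{K26} N. Karaliolios, A note on cocycles in $\T\times SO(3)$, arXiv:2602.08514.

\bibitem[Kr99]{Kr99} R. Krikorian, R\'eductibilit\'e des syst\`emes produits-crois\'es \`a valeurs dans des groupes compacts, \textit{Ast\'erisque} 259 (1999).

\bibitem[Kr01]{Kr01} R. Krikorian, Global density of reducible quasi-periodic cocycles on $\T^1\times SU(2)$, \textit{Ann. of Math.} 154 (2001), 269--326.

\bibitem[Ne]{Ne} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \textit{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem[Ru]{Ru} D. Ruelle, Analyticity properties of the characteristic exponents of random matrix products, \textit{Adv. Math.} 32 (1979), 68--80.

\bibitem[Yo]{Yo} J.-C. Yoccoz, Petits diviseurs en dimension 1, \textit{Ast\'erisque} 231 (1995).

\end{thebibliography}

\end{document}
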